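\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\lc}{\lambda_{\rm c}}
\title{Sampling the Critical Hard-Core Model in Near-Linear Time}
\author{Claude}
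\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every fixed $\Delta\ge3$, we sample the hard-core model on $n$-vertex graphs of maximum degree at most $\Delta$ in expected work $n\operatorname{polylog}(n/\varepsilon)$, with total variation error $\varepsilon$. The bound holds at every fugacity up to and including the tree-uniqueness threshold $\lc(\Delta)$. At the threshold, the best previous bound was $\widetilde O(n^{2+1/(\Delta-2)})$, and Glauber dynamics can need $\Omega(n^{3/2})$ steps. Above it, the problem is NP-hard. This answers a question of Miao.

The sampler changes one spin and repairs its surroundings by a nonreversible depth-first procedure, whose coins come from the fixed point of the infinite tree. We show that a repair removes any bias at its root at a cost linear in the susceptibility bound. Cycles are handled by a random vertex set that a walk is likely to meet before it closes a cycle, but that a self-avoiding walk meets only polylogarithmically often.
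\end{abstract}

\section{Introduction}\label{sec:intro}

The hard-core model is the standard example of a computational phase transition. Let $G=(V,E)$ be a simple graph with $n$ vertices and maximum degree at most $\Delta\ge3$. The hard-core law at fugacity $\lambda>0$ is
\[
 \mu(X)=Z^{-1}\lambda^{|X|},\qquad X\subseteq V\text{ independent}.
\]
Its uniqueness threshold on the $\Delta$-regular tree is $\lc=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$. For fixed $\lambda<\lc$, Glauber dynamics mixes in $O(n\log n)$ steps \cite{CLV21,CFYZ22,CE22}. For $\lambda>\lc$, approximate sampling is intractable unless $\mathrm{NP}=\mathrm{RP}$ \cite{Sly10,SS14,GSV16}.

At $\lambda=\lc$, polynomial-time sampling was obtained by Chen, Chen, Yin, and Zhang \cite{CCYZ25}. The best bound so far is the $\widetilde O(n^{2+1/(\Delta-2)})$ mixing time of Ju, Liu, and Yin \cite{JLY26}, who also show that Glauber dynamics can need $\Omega(n^{3/2})$ steps. Miao \cite{Miao26} avoided the corresponding slowdown for the zero-field ferromagnetic Ising model by sampling its even subgraphs. That route depends on spin-flip symmetry and positive cycle weights, and the hard-core model has neither. He posed the following problem, even with $n^{1+o(1)}$ work as the target.
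\begin{quote}
\emph{Is there a near-linear-time sampler for the hard-core model at $\lc$ on all graphs of maximum degree at most $\Delta$?}
\end{quote}
We show that there is.

\subsection{Sampling guarantee}

\begin{theorem}[Hard-core sampling at the tree-uniqueness threshold]\label{thm:main}
For every $\Delta\ge3$ there is a constant $C$ with the following property. If $G$ has maximum degree at most $\Delta$, $0<\lambda\le\lc$, and $0<\varepsilon<1/2$, then a sample within total variation distance $\varepsilon$ of $\mu$ can be generated in expected work at most $Cn\log^C(n/\varepsilon)$.
\end{theorem}The range of $\lambda$ is essentially optimal: for every fixed $\xi\in(0,1/2)$, sampling is already NP-hard at $\lambda=(1+\Theta(n^{-1/2+\xi}))\lc$ \cite[Corollary~1.8]{JLY26}.

\subsection{Proof strategy}\label{sec:strategy}

Put $d=\Delta-1$ and $p=1/d$, so that $\lc=p/(1-p)^{d+1}$. We write $\mu(v)$ for the probability that $v$ is occupied.

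\paragraph{Repairs.}
To insert a vertex, recursively remove its occupied neighbors. After removing a vertex, recursively insert each neighbor with probability $p$. On the infinite regular tree at $\lc$, these moves are in exact flux balance and form a critical branching process. They push the slow even--odd mode steadily in one direction, whereas single-site updates move it diffusively. On a general graph the recursion can find a neighbor missing. We then reverse its direction and continue, which preserves $\mu$ exactly.

The analysis of repairs is sensitive to cycles, so we first lower the fugacity on a suitable set. A path (always self-avoiding) with $k$ edges has \emph{weight} $d^{-k}$. It is \emph{closing} if its last vertex is adjacent to an earlier vertex other than its predecessor.

\begin{definition}[Guard]\label{def:guard}
Let $N\ge n$. A set $\cL\subseteq V$ is an \emph{$N$-guard} if
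\begin{enumerate}[label=(G\arabic*)]
\item for every vertex $v$, the closing paths from $v$ that avoid $\cL$ have total weight at most $\log^{-1/2}N$;
\item the paths with more than $\log^{23}N$ vertices in $\cL$ have total weight at most $N^{-2}$.
\end{enumerate}
\end{definition}

\begin{theorem}[Guards]\label{thm:guard}
In expected work $O(n\log^4N)$ one can generate a set that is an $N$-guard with probability $1-N^{-\omega(1)}$, uniformly over graphs with $n\le N$.
\end{theorem}

\begin{theorem}[Repairs]\label{thm:repair}
There are constants $T,N_0,C$, depending only on $\Delta$, with the following property. Let $\cL$ be an $N$-guard of $G$ with $N\ge N_0$, let $H$ be an induced subgraph, and let $0<t\le3$. Let $\mu$ be the hard-core law on $H$ with activities $\lc\exp(-t-T\one_\cL(z))$. For each $v\in H$, the repair kernel $P_v$ of Section~\ref{sec:kernel} preserves $\mu$. For every law $\nu$ on independent sets of $H$, the entropy drop $\cD=\KL(\nu\|\mu)-\KL(\nu P_v\|\mu)$ satisfies
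\[
 (\nu(v)-\mu(v))^2\le C\cD,
 \qquad
 \E_\nu[\text{work of }P_v]\le C\Bigl(\frac1t+\frac{\cD}{t^2}\Bigr).
\]
\end{theorem}

\paragraph{From repairs to samples.}
Revealing occupied vertices at unit rate expresses relative entropy as an integral over $t$ of squared marginal biases. By Theorem~\ref{thm:repair}, a repair at a uniformly random $t$ and a random vertex therefore contracts entropy at rate about $1/n$. Its expected work is about $\int dt/t$, which is logarithmic. Property (G2) limits the price of the guard to a polylogarithmic factor. The term $\cD/t^2$ is controlled by annealing, since at distance $\delta$ from the threshold only $\widetilde O(n\delta^2)$ entropy has to be removed.

\subsection{Related work}

\paragraph{Localization and tree recursions.}
Revealing occupied vertices is the field dynamics of Chen, Feng, Yin, and Zhang \cite{CFYZ21}, viewed as a localization scheme as in \cite{CE22}. Earlier bounds at criticality \cite{CCYZ25,CJ25,JLY26} exponentiate an integral of spectral independence constants, which is where their polynomial loss arises. We use that type of estimate only on the guard. Our deletion tree is Weitz's tree \cite{Weitz06} with random neighbor orders. The square-root potential is that of \cite{LLY13,SSSY17}, and its use for influences follows \cite{CLV20}. Ju, Liu, and Yin \cite{JLY26} also bound the variance of $|X|$ in order to anneal; we prove the version we need.

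\paragraph{Recursive and lifted moves.}
A repair has the shape of a recursive coupling \cite{GMP05}, with the unknown marginals replaced by $p$. Turning around in place of rejecting is the idea behind lifted chains \cite{DHN00} and event-chain Monte Carlo \cite{BKW09}.

\paragraph{Cycles.}
The guard is generated with the cycle proposals of \cite{Miao26}, and \eqref{eq:firsthit} below is the first-hit argument of that paper. Lemma~\ref{lem:meet} uses chains of bubbles, as in the lace expansion, together with a self-consistent killing rate. It is related to the birthday problem for nonbacktracking walks \cite{BGJ26,Dozier26}, but we do not use those results.

\paragraph{Organization.}
Section~\ref{sec:prelim} contains preliminaries. Section~\ref{sec:sampling} deduces Theorem~\ref{thm:main} from Theorems~\ref{thm:guard} and~\ref{thm:repair}, which are proved in Sections~\ref{sec:guard} and~\ref{sec:repair}. Section~\ref{sec:discussion} lists open problems. Appendix~\ref{app:scalar} proves an elementary inequality.

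\section{Preliminaries}\label{sec:prelim}

Logarithms are natural. The constants $c,C>0$ and those in $O(\cdot)$ depend only on $\Delta$ unless stated otherwise. Activities are written $\lambda_z=\lc e^{-\tau_z}$ with $\tau_z\ge0$. When the $\tau_z$ are bounded, every marginal lies in $[c,1-c]$.

\subsection{Entropy}

We use the standard inequality $\Ent f\ge\Var\sqrt f$ for $f\ge0$. We also use approximate tensorization \cite{CLV21,BCCPSV22}: if a hard-core law on a bounded-degree graph has marginals bounded away from $0$ and $1$, and bounded total influences under all pinnings, then
\begin{equation}\label{eq:AT}
 \KL(\nu\|\mu)\le C\sum_v\bigl(\KL(\nu\|\mu)-\KL(\nu G_v\|\mu)\bigr).
\end{equation}
Here $G_v$ is the heat-bath update at $v$, and $C$ depends only on these bounds. The influence of $v$ on $z$ is $\Psi(v,z)=\mu(z\mid v\in X)-\mu(z\mid v\notin X)$.

\subsection{The deletion tree}\label{sec:tree}

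A \emph{node} $\gamma$ carries a graph $H_\gamma$ and a vertex $z\in H_\gamma$. The root carries $(H,v)$. Pad the neighbors of $z$ in $H_\gamma$ with \emph{dummies} to fill $d$ slots, or $\Delta$ slots at the root. For an ordering $\pi=(z_1,\dots,z_d)$ of the slots, let $H_i=H_\gamma-\{z,z_1,\dots,z_i\}$. If $z_i$ is not a dummy, the child $c=(\pi,i)$ carries $(H_{i-1},z_i)$. Nodes are distinguished by their ancestry, and each line of descent traces a path in $H$.

Let $x_\gamma$ be the marginal of $z$ in $H_\gamma$, and $R_\gamma=x_\gamma/(1-x_\gamma)$. Put $x_c=0$ for dummies and $y_c=\log\frac{1-x_c}{1-p}$. For every ordering at a nonroot node,
\begin{equation}\label{eq:rec}
 R_\gamma=\lambda_z\prod_{i}(1-x_{(\pi,i)})=\frac p{1-p}\,e^{s-\tau_z},
 \qquad s=\sum_iy_{(\pi,i)}.
\end{equation}
In particular, $s$ does not depend on $\pi$. Write $\av\cdot$ for the average over all $d!\,d$ pairs $c=(\pi,i)$, and set
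\[
 \kappa_\gamma=\min\{\tau_z,1\}+\av{y_c^2},\qquad \rho_c=d\sqrt{x_\gamma x_c}.
\]
A node with a dummy slot has $\kappa_\gamma\ge c$. The \emph{influence walk} moves from $\gamma$ to $c$ with probability $\rho_c/(d!\,d)$ and otherwise dies. Let $P(\gamma,\gamma')$ be the probability that it visits $\gamma'$ when started at $\gamma$.

\begin{lemma}[Tree estimates]\label{lem:tree}
The following hold at every nonroot node.
\begin{enumerate}[label=(\roman*)]
\item $\av{\rho^2}\le1$, $\ c\kappa_\gamma\le1-\av\rho\le C\kappa_\gamma$, and $|\rho_c-1|+|x_\gamma-p|\le C\sqrt{\kappa_\gamma}$. Hence $\sum_{\gamma'}P(\gamma,\gamma')\kappa_{\gamma'}\le C$.
\item The influence walk traces some member of a family of paths of total weight $w$ with probability at most $\sqrt w$.
\item In $H_\gamma$, we have $\Psi(z,z')=\sum_{\gamma'}(-1)^{k}P(\gamma,\gamma')\sqrt{x_{\gamma'}/x_\gamma}$. The sum is over nodes $\gamma'$ with vertex $z'$, and $k$ is the depth of $\gamma'$ below $\gamma$.
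\item Two solutions of \eqref{eq:rec} with ratios in $[0,\lc]$ on a tree of depth $\ell$ differ at the top by $o_\ell(1)$, uniformly in the tree and the activities.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an ordering and let $\bar x=\avg_ix_i$. Put $f(x)=\lc(1-x)^d/(1+\lc(1-x)^d)$. By AM--GM, $x_\gamma\le(1-c\min\{\tau_z,1\})f(\bar x)$. The logarithmic derivative of $xf(x)$ is $1/x-d(1-f(x))/(1-x)$. It has negative derivative and vanishes at $p$, so $d^2xf(x)\le1-c(x-p)^2$. Now
\[
 \avg_i\rho_i^2=d^2x_\gamma\bar x,\qquad
 (\avg_i\rho_i)^2=d^2x_\gamma\bigl(\bar x-\Var_i\sqrt{x_i}\bigr).
\]
This gives $\av{\rho^2}\le1$ and the lower bound on $1-\av\rho$. The other bounds in (i) follow by Taylor expansion at $x_i=p$, $\tau_z=0$.

For (ii), apply Cauchy--Schwarz to the first nodes at which a member of the family has been traced, and use $\av{\rho^2}\le1$. For (iii), differentiate \eqref{eq:rec} using $\Psi(z,z')=\partial\log R_\gamma/\partial\log\lambda_{z'}$, and average over orderings. For (iv), use the coordinate $\operatorname{artanh}\sqrt x$. In it, the gradient of the recursion has $\ell_1$ norm $\avg_i\rho_i\le1-c\sum_i(x_i-p)^2$. Integrating along a segment shows that a maximal discrepancy $\eta$ among the children becomes at most $\eta(1-c\eta^2)$ at the parent.
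\end{proof}

One step of the recursion at the root expresses its influences through those of its children. Thus $\sum_{z}|\Psi(v,z)|\le C/\min\{1,\min_z\tau_z\}$ whenever the $\tau_z$ are bounded.

\subsection{Computational model}

As in \cite{Miao26}, the graph is given by incidence lists. Arithmetic, elementary functions, and uniform random variables have unit cost. The work bounds include all preprocessing.

\section{Sampling from Repairs and Guards}\label{sec:sampling}

Fix an $N$-guard $\cL$ with $N\ge N_0$. For $0<\delta\le2$, let $\mu^\delta$ be the hard-core law on $G$ at fugacity $\lc e^{-\delta}$. One step of the chain $P^\delta$ from $X$ is as follows.
\begin{enumerate}[label=(\roman*)]
\item Choose $v\in V$ uniformly. With probability $1/2$, apply $G_v$ and stop.
\item Otherwise choose $t\in[0,1]$ uniformly. Freeze each $z\in X$ independently with probability $1-\exp(-t-T\one_\cL(z))$, and let $S$ be the frozen set.
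\item Let $H$ be $G$ with $S$ and its neighbors deleted. If $v\in H$, apply to $X\setminus S$ the repair kernel $P_v$ on $H$ with parameter $\delta+t$.
\end{enumerate}
Under $\mu^\delta$ and given $S$, the set $X\setminus S$ has the law in Theorem~\ref{thm:repair}. Hence $P^\delta$ preserves $\mu^\delta$. The freezing coin of a vertex is drawn when that vertex is first inspected, which happens before it can be modified. Freezing therefore adds only constant work per move of the repair.

\begin{lemma}[Entropy and work]\label{lem:step}
For every $\nu$, the drop $\cD=\KL(\nu\|\mu^\delta)-\KL(\nu P^\delta\|\mu^\delta)$ is at least $\KL(\nu\|\mu^\delta)/(n\log^CN)$. The expected work of the step is at most $C\log(3/\delta)+C\cD/\delta^2$.
\end{lemma}

\begin{lemma}[Occupation variance]\label{lem:var}
We have $\Var_{\mu^\delta}|X|\le Cn\log(3/\delta)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
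For $\lambda\le\lc/e$, use Glauber dynamics \cite{CFYZ22,CE22}. Otherwise write $\lambda=\lc e^{-\delta}$ with $0\le\delta<1$. Let $N$ be the larger of $n/\varepsilon$ and a large constant, and generate $\cL$ by Theorem~\ref{thm:guard}. Put $\delta_j=\delta+2^{-j}$, $\mu_j=\mu^{\delta_j}$, and $J=\lceil\log_2(8N)\rceil$. Starting from $\varnothing$, run $\lceil n\log^{C+2}N\rceil$ steps of $P^{\delta_j}$ for each $j=0,\dots,J$, with $C$ from Lemma~\ref{lem:step}.

Suppose that $\cL$ is a guard. We claim that the relative entropy with respect to $\mu_j$ is at most $Cn(j+1)4^{-j}$ when stage $j$ begins, and at most $4^{-j}$ when it ends. The second bound follows from the first by Lemma~\ref{lem:step}. For $j=0$, the first holds because $\log Z\le Cn$. For $j\ge1$, the function $\log(\mu_{j-1}/\mu_j)$ has oscillation at most $n2^{-j}$. By Pinsker's inequality, the law $\nu$ after stage $j-1$ therefore satisfies
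\[
 \KL(\nu\|\mu_j)\le4^{1-j}+\KL(\mu_{j-1}\|\mu_j)+n2^{-j}\cdot2^{1-j}.
\]
The middle term is at most $4^{-j}\max_{\delta'\in[\delta_j,\delta_{j-1}]}\Var_{\mu^{\delta'}}|X|$, so Lemma~\ref{lem:var} proves the claim.

The entropy drops in stage $j$ sum to at most $Cn(j+1)4^{-j}$, and $\delta_j\ge2^{-j}$. By Lemma~\ref{lem:step}, the total expected work is $n\log^{O(1)}N$. The output is within $(n+1)2^{-J}\le\varepsilon/4$ of $\mu$. Finally, abort if the work exceeds $N^3$. Aborting and the failure of the guard add at most $\varepsilon/2$ to the error, and a failed guard adds $o(1)$ to the expected work.
\end{proof}

\paragraph{The revealing process.}
Both lemmas use the following process. Draw $X\sim\nu$ and reveal each occupied vertex $z$ at rate $r_z$. Let $\nu_s$ be the conditional law of $X$ given the set $S_s$ revealed by time $s$, and let $\mu_s$ be the corresponding conditional law for $\mu=\mu^\delta$. On the residual graph, $\mu_s$ is a hard-core law with activities multiplied by $e^{-sr_z}$. Put $w_s(z)=\nu_s(z)-\mu_s(z)$, which vanishes outside the residual graph, and $K(s)=\E\,\KL(\nu_s\|\mu_s)$.

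By the chain rule, $K(0)-K(s)$ is the relative entropy between two revealing processes, with intensities $r_z\nu_s(z)$ and $r_z\mu_s(z)$. For bounded times and rates, this gives
\begin{equation}\label{eq:Kprime}
 -K'(s)=\E\sum_zr_z\Bigl(\nu_s(z)\log\frac{\nu_s(z)}{\mu_s(z)}-w_s(z)\Bigr)
 \asymp Y(s):=\E\sum_zr_zw_s(z)^2 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
\emph{1. The price of the guard.}
Take $r=\one_\cL$ and $s\le T+1$. Put $B=\log^{23}N$. The influence walk dies with probability at least $cs$ at each visit to $\cL$. By (G2) and Lemma~\ref{lem:tree}(ii), it makes more than $B$ such visits with probability at most $1/N$. Hence the influences of $\mu_s$ satisfy
\[
 \sum_{z\in\cL}|\Psi(v,z)|\le C\min\{B,1/s\}\qquad\text{for every }v.
\]
Column sums obey the same bound, since $|\Psi(v,z)|\asymp|\Psi(z,v)|$.

The process $\nu_s(v)$ is a martingale. The process $\mu_s(v)$ would be one if the intensities were $r_z\mu_s(z)$, so its drift is $\sum_zr_zw_s(z)(1-\mu_s(z))\Psi(z,v)$. Convexity of the square and the Schur test give $Y'(s)\ge-C\min\{B,1/s\}Y(s)$. Thus $Y(s)\le B^CY(s')$ for $s\le s'\le T+1$, and \eqref{eq:Kprime} yields
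\[
 K(0)-K(T)\le C\int_0^TY\le B^{O(1)}\int_T^{T+1}Y\le B^{O(1)}K(T).
\]

\emph{2. The repairs.}
From time $T$, continue with $r\equiv1$ for one more time unit. At time $T+t$, the revealed set is the frozen set of step (ii). Let $\cD_{v,t}$ be the entropy drop of $P_v$ given this set, averaged over the set. By \eqref{eq:Kprime} and Theorem~\ref{thm:repair},
\[
 K(T)\le C\sum_v\int_0^1\cD_{v,t}\,dt+K(T+1).
\]
At time $T+1$, every $\tau_z$ is at least $1$, so \eqref{eq:AT} applies to $\mu_{T+1}$. The revealed set is generated from $X$ by the same channel under $\nu$ and $\mu$. By the chain rule, conditioning on it can only reduce the expected drop of $G_v$. Hence $K(T+1)\le C\sum_v\cD_v^{\rm G}$, where $\cD_v^{\rm G}$ is the drop of $G_v$ for $\nu$ and $\mu$.

Convexity and data processing give
\[
 \cD\ge\frac1{2n}\sum_v\Bigl(\cD^{\rm G}_v+\int_0^1\cD_{v,t}\,dt\Bigr).
\]
This proves the first assertion. For the second, average the work bound $C/(\delta+t)+C\cD_{v,t}/\delta^2$ over $v$ and $t$.
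\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:var}]
Take $\nu=\mu$ and $r\equiv1$. The quadratic variation of the martingale $\E_{\mu_s}|X|$ gives
\[
 \Var_\mu|X|=\int_0^1\E\sum_v\frac{\Cov_{\mu_s}(|X|,X_v)^2}{\mu_s(v)}\,ds+\E\Var_{\mu_1}|X|,
\]
where $v$ ranges over the residual graph. The last term is $O(n)$, since total influences are bounded.

By Lemma~\ref{lem:tree}(iii), the signed total influence of a nonroot node is $x_\gamma^{-1/2}\sum_{\gamma'}(-1)^kP(\gamma,\gamma')\sqrt{x_{\gamma'}}$. Replacing $x_{\gamma'}$ by $p$ leaves a bounded quantity, because the survival probabilities decrease with $k$. The replacement costs at most $C\sum_{\gamma'}P(\gamma,\gamma')\sqrt{\kappa_{\gamma'}}$. By Lemma~\ref{lem:tree}(i) and $\kappa\ge c(\delta+s)$, this is at most $C/\sqrt{\delta+s}$. Thus $\Cov_{\mu_s}(|X|,X_v)^2\le C/(\delta+s)$, and integration finishes the proof.
\end{proof}

\section{Constructing a Guard}\label{sec:guard}

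Call a quantity \emph{negligible} if it is $N^{-\omega(1)}$. In this section the letter $\Gamma$ denotes a cycle, with weight $w_\Gamma=d^{-|\Gamma|}$. For a path $\alpha$, let $D(\alpha)$ be the total weight of the cycles that share a vertex with $\alpha$. The paths from any given vertex have total weight at most $2n$.

\subsection{Exploration and intersection bounds}

Pad every vertex to $\Delta$ slots. An \emph{exploration} starts at a vertex with one forbidden slot. It repeatedly takes one of the $d$ nonbacktracking slots uniformly, and dies at a dummy or at a previously visited vertex. Each path from the start is traced with probability equal to its weight, for one of two fixed choices of forbidden slot.

Let $a_k$ be the total weight of the cycles that contain the $k$th vertex and no earlier one. With probability at least $w_\Gamma$, the exploration next goes around such a cycle $\Gamma$ and dies. These events are disjoint for different $(k,\Gamma)$. Hence
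\begin{equation}\label{eq:firsthit}
 \E\Bigl[\sum_{j\ge k}a_j\Bigm|\text{the first $k$ vertices}\Bigr]\le1 .
\end{equation}
In particular, $a_k\le1$ and $\sum_{\Gamma\ni v}w_\Gamma\le1$. Applying Markov's inequality each time the sum passes a multiple of $3$ gives $\Pr(\sum_ka_k\ge3j)\le2^{1-j}$. So the paths with $D(\alpha)>\log^2N$ have negligible total weight.

\begin{lemma}[Two paths meet rarely]\label{lem:meet}
The pairs of paths with more than $\log^{17}N$ common vertices have negligible total product weight.
\end{lemma}

\begin{proof}
\emph{1. A self-consistent rate.}
Let $\chi$ be continuous, with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Write $\phi(U)=\sum_{v\in U}\phi_v$. By Brouwer's theorem, there is $\phi\in[N^{-2},17]^V$ with
\[
 \phi_v=N^{-2}+16\sum_{\Gamma\ni v}w_\Gamma\,\chi(\phi(\Gamma)).
\]
For $x\ne y$, let $\mathcal B(x,y)$ be twice the total weight of the cycles through $x$ and $y$ with $\phi(\Gamma)\le1$. Put $\mathcal B(x,x)=0$. Then $\sum_y\mathcal B(x,y)\phi_y\le\phi_x/8$. Since $\mathcal B$ is symmetric and nonnegative, $\|\mathcal B\|\le1/8$. If $A_G$ is the adjacency matrix, then $\|d^{-2}A_G\|\le(d+1)/d^2\le3/4$.

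\emph{2. Paths with small $\phi$.}
Suppose that two paths, each with $\phi\le1/2$, have more than $\log^4N$ common vertices. By the Erd\H os--Szekeres theorem, at least $j=\lfloor\log^2N\rfloor$ of them occur in the same order along both, after reversing one path if necessary. Extend these to a maximal such sequence. By maximality, the two arcs between consecutive members are internally disjoint. They are either the same edge or form a cycle with $\phi\le1$. The total weight of all pairs of paths containing such a chain of $j$ vertices is at most
\[
 2(2n)^4\,\one^{\mathsf T}(\mathcal B+d^{-2}A_G)^{j-1}\one\le32n^5(7/8)^{j-1},
\]
which is negligible. Any path $\alpha$ splits greedily into at most $4\phi(\alpha)+1$ pieces, each a single vertex or with $\phi\le1/2$. So outside a negligible family of pairs,
\begin{equation}\label{eq:pieces}
 |\alpha\cap\alpha'|\le(4\phi(\alpha)+1)(4\phi(\alpha')+1)\log^4N .
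\end{equation}
The same holds with a cycle in place of $\alpha'$, by deleting one of its edges.

\emph{3. Long paths die.}
Run an exploration until it dies or its $\phi$-value reaches $1$, and call the resulting path $\alpha$. Then $\phi(\alpha)\le18$. Suppose that it dies first with probability less than $1/2$. Then
\[
 \frac12\le\E\phi(\alpha)\le\frac1N+16\,\E\sum_{\Gamma:\phi(\Gamma)\le2}w_\Gamma|\Gamma\cap\alpha| .
\]
By \eqref{eq:pieces}, the expected weight of the cycles with $\phi(\Gamma)\le2$ that meet $\alpha$ is at least $c/\log^4N$. The disjoint events behind \eqref{eq:firsthit} show that the exploration dies, with $\phi$-value at most $20$, with probability at least $c/\log^4N$. This conclusion also holds in the other case, and for every start.

A longer history only makes death more likely. Restarting $\log^6N$ times shows that the paths with $\phi(\alpha)>C\log^6N$ have negligible weight. Now apply \eqref{eq:pieces}.
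\end{proof}

\subsection{The cycle sample}

\begin{proof}[Proof of Theorem~\ref{thm:guard}]
Let $\cL$ be the union of the vertex sets of a Poisson sample of cycles with intensities $w_\Gamma\log^3N$. We generate it as in \cite{Miao26}. A trial picks a uniform vertex and slot, and then explores, with an independent horizon that permits the $k$th step with probability $1/k$. It outputs a cycle if the first repeated vertex is the start. A cycle $\Gamma$ of length $k$ is output with probability
\[
 2k\cdot\frac{d^{1-k}}{n\Delta}\cdot\frac1k=\frac{2d}{n\Delta}w_\Gamma .
\]
A trial costs $O(\log N)$ in expectation, and we run a Poisson number of them with mean $(n\Delta/2d)\log^3N$.

For (G1), a closing path consists of a stem followed by a traversal of a cycle that meets the stem only at its end. By the definition of $a_k$, the closing paths from $v$ whose stem has $D\le1/\log N$ have total weight at most $4d/\log N$. A stem with $D>1/\log N$ avoids $\cL$ with probability at most $e^{-\log^2N}$. The remaining closing paths that avoid $\cL$ therefore have negligible expected weight.

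For (G2), discard the paths with $D(\alpha)>\log^2N$. Any other path meets at most $2\log^5N$ sampled cycles, except with negligible probability. By Lemma~\ref{lem:meet}, the paths that share more than $\log^{17}N$ vertices with a sampled cycle have negligible expected weight. All remaining paths have at most $2\log^{22}N$ vertices in $\cL$. Markov's inequality completes the proof.
\end{proof}

\section{The Repair Kernel}\label{sec:repair}

\subsection{Definition and stationarity}\label{sec:kernel}

A repair consists of calls to nodes of the deletion tree. A call to $\gamma$, with vertex $z$, is made only when $X\subseteq H_\gamma$. It is entered, or exited, \emph{below} if $z\notin X$ and \emph{above} if $z\in X$. During the call it holds an ordering $\pi$, a position $i\in\{0,\dots,d\}$ with $X\subseteq H_i$, and a direction. Put $a=e^{-\tau_z/2}$.
\begin{enumerate}[label=\textbf{\arabic*.},leftmargin=*]
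\item \textbf{Enter.} If entered below, exit at once with probability $1-a$; otherwise draw $\pi$ uniformly and go to $(0,\up)$. If entered above, remove $z$ from $X$, draw $\pi$ uniformly, and go to $(d,\dn)$.
\item \textbf{Clear.} At $(i-1,\up)$ with $i\le d$, call child $i$ if $z_i\in X$. Otherwise go to $(i,\up)$.
\item \textbf{Refill.} At $(i,\dn)$ with $i\ge1$, call child $i$ with probability $p$. Otherwise go to $(i-1,\dn)$. A call to a dummy does nothing.
\item \textbf{Return.} When child $i$ returns, go to $(i-1,\dn)$ if $z_i\in X$, and to $(i,\up)$ otherwise.
\item \textbf{Exit.} At $(0,\dn)$, exit. At $(d,\up)$, with probability $a$ add $z$ to $X$ and exit; otherwise go to $(d,\dn)$.
\end{enumerate}
The root uses $\Delta$ positions in place of $d$, with the same $p$. The kernel $P_v$ calls the root with probability $1/2$ if $v\in X$ and $p/2$ if $v\notin X$. Otherwise it keeps $X$. With a stack and an array of deletion marks, each move takes constant work.

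Give a state with current set $X$ a \emph{mass} equal to $\mu(X)$ times the following coefficient. Initial and final states have coefficient $1$. At a nonroot node, entry and exit below have coefficient $W_\gamma$, and entry and exit above have $W_\gamma(1-p)/p$. Position $i$, for each ordering and direction, has
\[
 w_i=aW_\gamma(1-p)^{-i}/d!,\qquad\text{and child $(\pi,i)$ has }W_c=pw_i .
\]
At the root, use $p/2$ below, $1/2$ above, and $\Delta!$ in place of $d!$.

Every noninitial state receives exactly its own mass. At the slots, this follows from $w_{i-1}=(1-p)w_i=W_c(1-p)/p$ and $w_{i-1}+W_c=w_i$. At the top of a node, it follows from $\mu(X+z)=\lambda_z\mu(X)$ and $\lambda_z=a^2p/(1-p)^{d+1}$. At the bottom, $d!\,w_0+(1-a)W_\gamma=W_\gamma$.

By induction on the number of moves, a run started from $\mu$ visits each state at most its mass many times in expectation. So the run terminates almost surely. Its output law is at most $\mu$ pointwise, and hence equals $\mu$.

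The total mass entering $\gamma$ below is $m_\gamma=W_\gamma\,\mu(X\subseteq H_\gamma-z)$. At a nonroot node, the child $c=(\pi,i)$ has
\begin{equation}\label{eq:omega}
 \frac{m_c}{m_\gamma}=\frac{\omega_c}{d!},\qquad
 \omega_c=p\exp\Bigl(-\frac{\tau_z}2+\sum_{j\le i}y_{(\pi,j)}\Bigr).
\end{equation}

\subsection{Weights on the deletion tree}

The work is governed by the masses $\omega_c$, and the bias bound by $x_c^2/\omega_c$. We show that both are subcritical. Put $\beta=(1+p)/4$ and
\[
 Q^{1/4}_c=d\,\omega_c\Bigl(\frac{R_c}{R_\gamma}\Bigr)^{\beta},\qquad
 Q^{3/4}_c=\frac{d\,x_c^2}{\omega_c}\Bigl(\frac{R_c}{R_\gamma}\Bigr)^{3\beta-2},
\]
with value $0$ at dummies. Let $\Lambda(y)=(1+p)\log(d-(d-1)e^y)+(1-p)y$, and note that $dx_c=d-(d-1)e^{y_c}$. Substituting \eqref{eq:rec} and \eqref{eq:omega} gives, for $b\in\{1/4,3/4\}$,
\begin{equation}\label{eq:Q}
 Q^b_{(\pi,i)}=\exp\Bigl(b\Lambda(y_i)+b(1-p)(s-\tau_z)\pm\frac12\Bigl(\sum_{j<i}y_j-\sum_{j>i}y_j\Bigr)\Bigr).
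\end{equation}
The sign is $+$ for $b=1/4$. These weights are bounded, and $|Q^b_c-1|\le C\sqrt{\kappa_\gamma}$. If the value $y_j$ of each slot did not depend on the ordering, then $\av{Q^b}$ would equal $e^{-b(1-p)\tau_z}F_b(y)$, where
\begin{equation}\label{eq:F}
 F_b(y)=e^{b(1-p)s}\avg_i\,e^{b\Lambda(y_i)}\int_0^1\prod_{j\ne i}\bigl((1-\theta)e^{-y_j/2}+\theta e^{y_j/2}\bigr)\,d\theta .
\end{equation}

\begin{lemma}[Scalar inequality]\label{lem:scalar}
If all $x_i\in[0,\lc/(1+\lc)]$, then $F_b(y)\le1-c|y|^2$ for $b\in\{1/4,3/4\}$. Near $y=0$, moreover, $F_{3/4}(y)\le1-c|y|^2-0.3(1-p^2)s^2$.
\end{lemma}

The proof is in Appendix~\ref{app:scalar}. Cycles make the $y_j$ depend on the ordering. The guard allows a bounded correction factor to absorb this dependence.

\begin{proposition}[Corrected weights]\label{prop:static}
One can choose $T$, $N_0$, and $c,\kappa_0>0$ so that, in the setting of Theorem~\ref{thm:repair}, there are numbers $h_\gamma\in[1,2]$ with the following property. Put $h_c=h_\gamma$ at dummies and $\sigma_\gamma^2=\av{(h_c/h_\gamma-1)^2}$. At each nonroot node,
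\[
 \av{Q^bh_c/h_\gamma}\le1-c(\kappa_\gamma+\sigma_\gamma^2),\qquad b\in\{1/4,3/4\}.
\]
If $\kappa_\gamma\le\kappa_0$ and $b=3/4$, the right side can be lowered by $0.3(1-p^2)s^2$.
\end{proposition}

\begin{proof}
In this proof, the constants $c,C$ do not depend on $T\ge1$.

\emph{1. Dependence on the ordering.}
Let $\zeta_\gamma$ be the expected number of visits that the influence walk from $\gamma$ makes to neighbors of $z$ at depth two or more. Suppose $z\notin\cL$, and swap two consecutive real slots $z_i,z_{i+1}$. Only their own ratios change. In $H_{i-1}$, deleting $z_{i+1}$ multiplies the ratio of $z_i$ by
\[
 \frac{\Pr(z_{i+1}\notin X\mid z_i\in X)}{\Pr(z_{i+1}\notin X\mid z_i\notin X)}=e^{O(|\Psi(z_i,z_{i+1})|)}.
\]
If $z_i\notin\cL$, then $x_\gamma,x_c\ge c$, and Lemma~\ref{lem:tree}(iii) gives $|\Psi(z_i,z_{i+1})|\le C\zeta_\gamma$. The same argument applies to $z_{i+1}$. A slot in $\cL$ has $x_c\le Ce^{-T}$ in every ordering, and forces $\kappa_\gamma\ge c$. Comparing \eqref{eq:Q} with the values from a single ordering $\pi$, and then averaging over $\pi$, gives
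\[
 \av{Q^b}\le e^{-b(1-p)\tau_z}\,\E_\pi F_b(y^\pi)+C\zeta_\gamma+Ce^{-T/4}\kappa_\gamma .
\]
If $z\in\cL$, then simply $\av{Q^b}\le Ce^{-T/8}$. For large $T$, Lemma~\ref{lem:scalar} therefore gives
\begin{equation}\label{eq:uncorrected}
 \av{Q^b}\le1-c\kappa_\gamma+C\zeta_\gamma,
\end{equation}
with the additional term $-0.3(1-p^2)s^2$ when $b=3/4$ and $\kappa_\gamma\le\kappa_0$.

\emph{2. Returns are rare.}
Let $\Theta_\gamma=\sum_{\gamma'}P(\gamma,\gamma')\zeta_{\gamma'}$. It is the expected number of pairs of nonconsecutive nodes of the walk whose vertices are adjacent. The later node of such a pair has a dummy slot and belongs to at most $\Delta$ pairs as the later node. By Lemma~\ref{lem:tree}(i), a walk from any node visits $O(1)$ nodes with a dummy slot in expectation. Hence $\Theta_\gamma$ is at most $C$ times the probability of tracing a closing path.

A step into or out of $\cL$ has probability $O(e^{-T/2})$, and it is taken from a node with $\kappa\ge c$. So such a step ever occurs with probability $O(e^{-T/2})$. With (G1) and Lemma~\ref{lem:tree}(ii), we obtain
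\[
 0\le\Theta_\gamma\le\vartheta:=C\bigl(e^{-T/2}+\log^{-1/4}N\bigr).
\]

\emph{3. The correction.}
Put $\iota_c=\Theta_c-\Theta_\gamma$, with $\iota_c=0$ at dummies. Since $\Theta_\gamma=\zeta_\gamma+\av{\rho_c\Theta_c}$, we have $\av{\rho\iota}=-\zeta_\gamma+\Theta_\gamma(1-\av\rho)$. By Lemma~\ref{lem:tree}(i),
\[
 \av\iota\le-\zeta_\gamma+C\vartheta\kappa_\gamma+C\sqrt{\kappa_\gamma\av{\iota^2}}.
\]
Let $K$ be a constant, assume $K\vartheta\le1/64$, and set $h=1+K\Theta-K\Theta^2/(4\vartheta)$. Then $h\in[1,2]$ and
\[
 h_c-h_\gamma=K\Bigl(1-\frac{\Theta_\gamma}{2\vartheta}\Bigr)\iota_c-\frac K{4\vartheta}\iota_c^2,\qquad |h_c-h_\gamma|\le K|\iota_c|.
\]
Using $|Q^b_c-1|\le C\sqrt{\kappa_\gamma}$ and Young's inequality gives
\[
 \av{Q^b(h_c-h_\gamma)}\le K\Bigl(-\frac{\zeta_\gamma}2+C\vartheta\kappa_\gamma-\frac{\av{\iota^2}}{8\vartheta}\Bigr).
\]
Consequently $\av{Q^bh_c/h_\gamma}\le\av{Q^b}-K\zeta_\gamma/4+CK\vartheta\kappa_\gamma-\sigma_\gamma^2$. Choose $K$ to cancel the term $C\zeta_\gamma$ in \eqref{eq:uncorrected}. Then choose $T$ and $N_0$ so that $K\vartheta$ is sufficiently small.
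\end{proof}

From now on $T$ is fixed, and constants may depend on it. In particular, $m_c\asymp m_\gamma$ for every real child.

\subsection{Dissipation, bias, and work}

Start the repair from $\nu$. The \emph{density} $f$ of a state is its expected number of visits divided by its mass. By mass balance, the density of a state is the average of the densities of its predecessors, weighted by the mass they send. Telescoping $f\log f$ over all states gives
\begin{equation}\label{eq:telescope}
 \cD=\sum_{\text{noninitial states}}\text{mass}\times\Ent_{\text{predecessors}}(f).
\end{equation}

At a node, average the densities over $X$ in proportion to mass. Write $A^\up,A^\dn$ for the averages at entry and exit below, and $B^\dn,B^\up$ for those at entry and exit above. For each ordering, write $F_i^\up,F_i^\dn$ for the averages at position $i$. For $c=(\pi,i)$, let $J_c$ be the average at $(i-1,\up)$ over sets with $z_i\notin X$. At a dummy, set both $A_c$ and both $B_c$ equal to $F_i^\dn$. The rules of Section~\ref{sec:kernel} give
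\begin{equation}\label{eq:flux}
\begin{aligned}
 F_0^\up&=A^\up,& B^\up&=\E_\pi F_d^\up,\\
 F_d^\dn&=aB^\dn+(1-a)F_d^\up,& A^\dn&=a\,\E_\pi F_0^\dn+(1-a)A^\up,\\
 F_{i-1}^\up&=(1-x_c)J_c+x_cB_c^\dn,& F_i^\up&=(1-p)J_c+pA_c^\dn,\\
 F_{i-1}^\dn&=(1-x_c)A_c^\up+x_cB_c^\up,& F_i^\dn&=A_c^\up .
\end{aligned}
\end{equation}
Let $\cE_\gamma$ be the sum of the squared differences of square roots over the following pairs, for all orderings and slots:
\begin{itemize}
\item $(J_c,A_c^\dn)$, any two values of $F_d^\up$, and any two values of $F_0^\dn$;
\item $(B^\dn,F_d^\up)$ and $(A^\up,F_0^\dn)$, these two types with coefficient $1-a$.
\end{itemize}
Each pair merges at a state of the node. By \eqref{eq:telescope}, the inequality $\Ent f\ge\Var\sqrt f$, and Cauchy--Schwarz over $X$,
\begin{equation}\label{eq:budget}
 \sum_\gamma m_\gamma\cE_\gamma\le C\cD .
\end{equation}

We now fix a direction at $\gamma$, give its children the opposite direction, and omit the arrows. Sums over nodes will include both directions. By \eqref{eq:flux}, each of the relations
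\begin{equation}\label{eq:ideal}
 F_0=A,\qquad F_d=B,\qquad F_i=A_c,\qquad F_{i-1}=(1-x_c)A_c+x_cB_c
\end{equation}
holds up to an error $O(\sqrt{\cE_\gamma})$ after taking square roots. This is also true at the root, with $\Delta$ in place of $d$. Define
\[
 g_\gamma=\sqrt B-\sqrt A,\qquad u_\gamma=\log(B/A),
\]
where $u_\gamma$ is clipped to $[-1,1]$ and is $0$ if $A=B=0$. Let $\epsilon_0>0$ be a small constant, chosen last. A nonroot node is \emph{calm} in the given direction if $A>0$, $\cE_\gamma\le\epsilon_0^2A$, and $|u_c|\le\epsilon_0$ for every child. At such a node, put
\[
 \epsilon^2=\cE_\gamma/A,\qquad U^2=\av{u_c^2},\qquad \eta^2=\av{u_c^2}-\av{u_c}^2 .
\]

\begin{lemma}[Nodes that are not calm]\label{lem:notcalm}
There is a constant $\ell$ such that, if a nonroot node $\gamma$ is not calm, then $A,B,A_c,B_c\le C\cE^*_\gamma$. Here $\cE^*_\gamma$ is the sum of $\cE_{\gamma'}$ over $\gamma$ and its descendants within $\ell$ generations.
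\end{lemma}

\begin{lemma}[Local inequalities]\label{lem:local}
Define
\[
 \mathcal V_\gamma=\frac{m_\gamma\,g_\gamma^2}{h_\gamma\,R_\gamma^{3\beta-2}\,e^{-(1-p)u_\gamma/4}},\qquad
 \mathcal M_\gamma=m_\gamma A\,h_\gamma R_\gamma^\beta e^{\beta u_\gamma}.
\]
If $\epsilon_0$ is small enough, every calm node satisfies
\begin{align}
 \mathcal V_\gamma+c\,m_\gamma A(\kappa_\gamma U^2+\eta^2)&\le\sum_c\mathcal V_c+Cm_\gamma\cE_\gamma,\label{eq:energy}\\
 \sum_c\mathcal M_c&\le(1-ct)\mathcal M_\gamma+\frac Ct\,m_\gamma A(\kappa_\gamma U^2+\eta^2+\epsilon^2).\label{eq:mass}
\end{align}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:repair}]
Stationarity was shown in Section~\ref{sec:kernel}. Note that $\mathcal V_\gamma\asymp m_\gamma g_\gamma^2$ and $\mathcal M_\gamma\asymp m_\gamma A$. At a node that is not calm, Lemma~\ref{lem:notcalm} bounds $\mathcal V_\gamma$, $\mathcal M_\gamma$, and $\sum_c\mathcal M_c$ by $Cm_\gamma\cE^*_\gamma$. By \eqref{eq:budget}, $\sum_\gamma m_\gamma\cE_\gamma^*\le C\cD$. Summing this bound and \eqref{eq:energy} over the finite tree gives
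\begin{equation}\label{eq:summed}
 \sum_{c\text{ child of the root}}\mathcal V_c+\sum_{\gamma\text{ calm}}m_\gamma A(\kappa_\gamma U^2+\eta^2)\le C\cD .
\end{equation}

\emph{Bias.}
At the root, $A^\up=(1-\nu(v))/(1-\mu(v))$ and $B^\dn=\nu(v)/\mu(v)$. Both are bounded. By \eqref{eq:ideal} and \eqref{eq:summed}, $(\sqrt{B^\up}-\sqrt{A^\up})^2\le C\cD$. A final state containing $v$ receives half of its mass from the exit above and half from the initial state. So \eqref{eq:telescope} gives $(\sqrt{B^\up}-\sqrt{B^\dn})^2\le C\cD$. Since $\nu(v)-\mu(v)=\mu(v)(1-\mu(v))(B^\dn-A^\up)$, the bias bound follows.

\emph{Work.}
The entry and exit densities at the root are bounded. By \eqref{eq:ideal}, its children have $\mathcal M_c\le C(1+\cD)$. Summing \eqref{eq:mass}, and using \eqref{eq:budget} and \eqref{eq:summed}, gives
\[
 t\sum_\gamma\mathcal M_\gamma\le C+C\cD/t .
\]
By \eqref{eq:ideal}, all averaged densities at a node are $O(A+\cE_\gamma)$. The expected number of moves is therefore at most $C+C\sum_\gamma m_\gamma(A+\cE_\gamma)\le C(1/t+\cD/t^2)$.
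\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:notcalm}]
Iterating \eqref{eq:ideal} bounds all densities within $\ell$ generations by $C_\ell(A+\cE_\gamma^*)$. It suffices to show that $\gamma$ is calm when $\ell$ is large, $A=1$, and $\cE^*_\gamma$ is small enough in terms of $\ell$. The densities, marginals, and activities in these generations lie in a compact set, and there are finitely many tree shapes. So it is enough to show $|u_c|\le\epsilon_0/2$ when $\cE^*_\gamma=0$.

In that case \eqref{eq:ideal} is exact. It gives $(1-x_c)F_i\le F_{i-1}$, and hence $RB\le\lambda_zA$ at each node. Applied to the children, this gives $A_c\ge cF_{i-1}$, so $A>0$ down to generation $\ell-1$. The ratios $\widetilde R=RB/A$ lie in $[0,\lc]$ and satisfy $\widetilde R_\gamma=\lambda_z\prod_i(1+\widetilde R_{(\pi,i)})^{-1}$. This is the recursion \eqref{eq:rec}. Lemma~\ref{lem:tree}(iv) and $R\ge c$ finish the proof.
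\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Normalize $m_\gamma=A=1$ and omit the subscript from $\kappa,\sigma,g,h$. Put $\chi=\kappa+\sigma^2+U^2$. There are boundedly many children, so each $|u_c|$ is $O(U)$ and each $|u_c-\av u|$ is $O(\eta)$.

\emph{1. The perturbed recursion.}
Define
\[
 k_c=\log\bigl(1+x_c(e^{u_c}-1)\bigr),\qquad \theta_c=\frac{e^{k_c/2}-1}{e^{u_c/2}-1},
\]
with $\theta_c=x_c$ when $u_c=0$. By \eqref{eq:ideal}, for every ordering,
\begin{equation}\label{eq:R1}
 \log A_{(\pi,i)}=-\sum_{j\le i}k_j+O(\epsilon),\qquad u_\gamma=-\sum_jk_j+O(\epsilon).
\end{equation}
For $g$ we need a smaller error term:
\begin{equation}\label{eq:R2}
 g=-d\av{\theta_cg_c}+O\bigl(\epsilon\sqrt\chi+\epsilon^2\bigr).
\end{equation}
In the downward direction, $\sqrt{F_{i-1}}-\sqrt{F_i}=\theta_cg_c$ exactly. In the upward direction, this difference equals
\[
 \sqrt{(1-x_c)J_c+x_cB_c}-\sqrt{(1-p)J_c+pA_c}.
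\]
Its value at $J_c=A_c$ is $\theta_cg_c$. Its derivative in $J_c$ is $O(|x_c-p|+U+\epsilon)$, and $J_c-A_c=O(\epsilon)$. Exchanging a square root with $\E_\pi$ costs $O(\epsilon^2)$. The terms with coefficient $1-a$ in \eqref{eq:flux} cost $O(\epsilon\sqrt{1-a}+\epsilon^2)$, and $1-a\le C\kappa$. Summing over positions proves \eqref{eq:R2}.

\emph{2. The nonlinear weights.}
Put $\cQ_c=0$ at dummies, and otherwise
\[
 \cQ_c=Q_c^{3/4}\frac{h_c}h\,\mathcal N_c,\qquad
 \mathcal N_c=\Bigl(\frac{\theta_c}{x_c}\Bigr)^2e^{-(1-p)(u_c-u_\gamma)/4}.
\]
We claim that
\begin{equation}\label{eq:claim}
 \av\cQ\le1-c\chi+C\eta^2+C\epsilon .
\end{equation}
If $\kappa>\kappa_0$, this follows from Proposition~\ref{prop:static}, since $\mathcal N_c=1+O(\epsilon_0)$.

If $\kappa\le\kappa_0$, we may assume that there are no dummies. We have $x_c=p-(1-p)y_c+O(y_c^2)$ and
\[
 k=xu+\frac{x(1-x)}2u^2+O(|u|^3),\qquad
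 \log\frac\theta x=\frac{1-x}4u+\frac{(1-x)(1-3x)}{32}u^2+O(|u|^3).
\]
Insert these and \eqref{eq:R1} into $\log\mathcal N_c$. The linear part is $\frac{1-p}4(u_c-\avg_ju_{(\pi,j)})$, which has mean zero and size $O(\eta)$. The quadratic part has mean
\[
 \Bigl(\frac{1-p}2+\frac{d(1-p)^2}4\Bigr)\av{yu}+\Bigl(\frac{(1-p)(1-3p)}{16}-\frac{(1-p)^2}8\Bigr)\av{u^2}
 =(1-p^2)\Bigl(\frac{d\av{yu}}4-\frac{\av{u^2}}{16}\Bigr).
\]
The remainder is $O(U\chi+\epsilon)$. Write $\bar u=\av u$, so that $d\av{yu}=s\bar u+O(\eta\sqrt\chi)$. Since $Q_c^{3/4}h_c/h=1+O(\sqrt\chi)$, Proposition~\ref{prop:static} gives
\[
 \av\cQ\le1-c(\kappa+\sigma^2)-(1-p^2)\Bigl(0.3s^2-\frac{s\bar u}4+\frac{\bar u^2}{16}\Bigr)+O(\eta\sqrt\chi+U\chi+\epsilon).
\]
The quadratic form is positive definite, because $1/16<4\cdot0.3/16$. Young's inequality and $U\le\epsilon_0$ now give \eqref{eq:claim}.

\emph{3. Proof of \eqref{eq:energy}.}
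If all slots are dummies, then $U=0$ and $g=O(\epsilon)$, and we are done. Otherwise put $\alpha_c=-d\theta_cg_c/\cQ_c$ for real children, and $\bar\alpha=\av{\cQ\alpha}/\av\cQ$. By \eqref{eq:omega}, $\sum_c\mathcal V_c$ and $\mathcal V_\gamma$ are the same positive multiple, of order one, of $\av{\cQ\alpha^2}$ and $g^2$. We use the identity
\[
 \av{\cQ\alpha^2}-\av{\cQ\alpha}^2=(1-\av\cQ)\av{\cQ\alpha^2}+\av\cQ\,\av{\cQ(\alpha-\bar\alpha)^2}.
\]
Since $\av{\cQ\alpha^2}\asymp U^2$, the first term on the right is at least $c\chi U^2-C(\eta^2+\epsilon)U^2$ by \eqref{eq:claim}. The second term is nonnegative.

If $\kappa\le\kappa_0$, then $\alpha_c=-\frac12u_c(1+O(\sqrt\chi+\epsilon))$, so the second term is also at least $c\eta^2-C(\chi+\epsilon^2)U^2$. We use a small multiple of this bound. If $\kappa>\kappa_0$, then $\eta^2\le\chi U^2/\kappa_0$. In both cases,
\[
 \av{\cQ\alpha^2}-\av{\cQ\alpha}^2\ge c(\chi U^2+\eta^2)-C(\eta^2+\epsilon)U^2 .
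\]
By \eqref{eq:R2}, $g^2\le\av{\cQ\alpha}^2+O(U\epsilon\sqrt\chi+\epsilon^2)$. For small $\epsilon_0$, the term $C\eta^2U^2$ is absorbed by $c\eta^2$. Since $U^2\le\chi$, the terms $\epsilon U^2$ and $U\epsilon\sqrt\chi$ are at most a small multiple of $\chi U^2$ plus $C\epsilon^2$. This proves \eqref{eq:energy}.

\emph{4. Proof of \eqref{eq:mass}.}
By \eqref{eq:omega},
\[
 \sum_c\mathcal M_c/\mathcal M_\gamma=\av{Q_c^{1/4}(h_c/h)\,A_ce^{\beta(u_c-u_\gamma)}}.
\]
By \eqref{eq:R1}, for $c=(\pi,i)$,
\[
 A_ce^{\beta(u_c-u_\gamma)}=1+(2\beta-ip)\bar u+O(\eta+\epsilon+U\sqrt\kappa+U^2).
\]
The term $2\beta-ip$ has mean zero over $i\in\{1,\dots,d\}$. Proposition~\ref{prop:static} and Young's inequality therefore bound the ratio by $1-c\kappa+C(\eta+\epsilon+U^2)$. Finally $\kappa\ge t/3$, so $U^2\le3\kappa U^2/t$. Also $C(\eta+\epsilon)\le ct/6+C'(\eta^2+\epsilon^2)/t$. This gives \eqref{eq:mass}.
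\end{proof}

\section{Discussion and open problems}\label{sec:discussion}

For the hard-core model on bounded-degree graphs, the critical slowdown is a property of the dynamics and not of the sampling problem. Near-linear work suffices up to the last fugacity at which sampling is tractable for a fixed $\lambda$.

\paragraph{Other critical models.}
Miao \cite{Miao26} asks the same question for the zero-field antiferromagnetic Ising model, and we have not settled that case. Theorem~\ref{thm:guard} concerns only the graph. Another two-spin system would need its own repair kernel and revealing process, with analogues of Lemma~\ref{lem:scalar} and \eqref{eq:claim}.

\paragraph{The constants.}
Our exponent of the logarithm depends on $\Delta$, and we have not made it explicit. It arises from the price of the guard in Lemma~\ref{lem:step}. Is the guard needed at all, and can the work be made near-linear uniformly in the degree?

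\appendix

\section{The Scalar Inequality}\label{app:scalar}

\begin{proof}[Proof of Lemma~\ref{lem:scalar}]
Put $D=d-1$ and $L(y)=(d+1)y^2/24$. We have
\[
 \int_0^1\bigl((1-\theta)e^{-y/2}+\theta e^{y/2}\bigr)^Dd\theta=\frac{\sinh(dy/2)}{d\sinh(y/2)}\le e^{DL(y)},
\]
because $r^2/6-\log(\sinh r/r)$ increases with $|r|$. Apply H\"older's inequality to the integral in \eqref{eq:F}, and then $r\le e^{r-1}$ to the average over $i$. This gives
\[
 F_b(y)\le\exp\bigl(\avg_i\Xi(y_i)\bigr),\qquad
 \Xi(y)=e^{b\Lambda(y)-L(y)}-1+bDy+dL(y).
\]
It suffices to show $\Xi(y)\le-cy^2$. Write $X=d-De^y=dx$.

\emph{1. The case $y\ge0$.}
Here $Xe^{Dy}\le1$, so $\Lambda=\log X+p(\log X+Dy)\le\log X$. Hence $e^{b\Lambda}\le f(y):=X^qe^{q'y}\le1$, where $(q,q')=(\frac{1+p}4,\frac{1-p}4)$ for $b=1/4$ and $(q,q')=(\frac34,0)$ for $b=3/4$. In both cases $f(0)=1$ and $f'(0)=-bD$. With $k=De^y/X$,
\[
 f''=-q(1-q)fk^2-q(1+2q')fk+q'^2f .
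\]
Since $fk\ge D$, $fk^2\ge D^2$, and $f\le1$, we get $f''(y)\le f''(0)\le-\frac3{16}D^2-\frac D2$. Therefore
\[
 \Xi(y)\le\Bigl(-\frac{3D^2}{32}-\frac D4+\frac{(D+1)(D+2)}{24}\Bigr)y^2
 =-\Bigl(\frac{5D^2}{96}+\frac D8-\frac1{12}\Bigr)y^2\le-cy^2 .
\]

\emph{2. The case $y\le0$.}
Put $u=-dy$. The bound $x\le\lc/(1+\lc)$ gives $u\le d\log(1+p((1-p)^{-d}-1))$. For $d\ge6$ this is less than $2$, since $(1-p)^{-d}<3$. For $d=2,3,4,5$ it is less than $1.84$ by direct evaluation.

The function $(1+bu-(1+u)^b)/u^2$ is decreasing. At $u=2$ it exceeds $0.045>1/24$ for both values of $b$. So with $r_0=bu-u^2/24$,
\[
 b\log(1+u)\le\log(1+r_0)-cu^2\qquad(0\le u\le2).
\]
Also $\frac{d}{du}\log X=(1-p)/(de^{-y}-D)\le(1-p)/(1+u)$, which gives
\[
 \Lambda\le(1-p^2)\log(1+u)-p(1-p)u,\qquad L=p(1+p)u^2/24 .
\]
Let $r=-bDy-dL=(1-p)bu-(1+p)u^2/24$ and $\psi(r)=r-\log(1+r)$. Combining the last two displays yields
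\[
 b\Lambda-L\le r-(1-p^2)\psi(r_0)-cu^2 .
\]
For $u\le2$ we have $0\le r\le(1-p)r_0$. Since $\psi$ is convex and increasing on $[0,\infty)$ with $\psi(0)=0$, it follows that $\psi(r)\le(1-p^2)\psi(r_0)$. Thus $e^{b\Lambda-L}\le(1+r)e^{-cu^2}$, and $\Xi(y)\le-c'y^2$.

\emph{3. The refinement.}
By the first assertion, the Hessian of $F_{3/4}$ at $0$ is negative definite. By symmetry, it preserves the line spanned by $\one$ and its orthogonal complement. On that line, $s=dy$ and
\[
 \log F_b(y\one)=(d^2-1)\Bigl(\frac1{24}-\frac b2\Bigr)y^2+O(|y|^3).
\]
For $b=3/4$, the main term is $-\frac13(1-p^2)s^2$. Since $0.3<1/3$, the refinement follows.
\end{proof}

\end{document}
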